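\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\W}{\mathcal{W}}
\DeclareMathOperator{\osc}{osc}
\allowdisplaybreaks

\begin{document}
\title[H\"older densities for perturbed IFS]
{H\"older continuous densities for perturbed iterated function systems with overlaps, and local times of Weierstrass functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\thanks{{\em Key words and phrases.} Iterated function systems, continuous density, solenoidal attractor, Weierstrass function, local time}

\begin{abstract}
Perturb the translations of the iterated function system $\{\gamma x+a_i\}_{i=0}^{b-1}$ by a function $\phi$ of an orbit of $z\mapsto bz$ mod $1$. We prove that the invariant measure has a H\"older continuous density in the whole range $b\gamma>1$. This holds for every analytic $\phi$ which is not a coboundary, and for an open and dense set of $\phi$ in $C^2$. We also prove that the Weierstrass function $\sum\lambda^n\cos(2\pi b^nx)$, with $b$ an integer and $1/b<\lambda<1$, has a H\"older continuous local time. Its graph has positive and finite Hausdorff measure in its dimension $D$, and all its level sets have dimension at most $D-1$.

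The main step shows that, near any point with very many codings, a definite part of the measure is almost invariant under a small translation.
\end{abstract}

\maketitle

\section{Introduction and Statements of Results}

Let $b\geq2$ be an integer and $0<\gamma<1$. Consider the iterated function system (IFS) $\{\gamma x+a_i\}_{i=0}^{b-1}$ on the line, with equal probabilities. Its invariant measure is singular if $b\gamma<1$. If $b\gamma>1$, the entropy exceeds the rate of contraction and one hopes for a density, but Erd\H{o}s \cite{Er} found singular examples. The dimension of the measure is now understood \cite{Ho,KK}. The existence of a density for a given system is more delicate, and so is its continuity.

One way around the arithmetic obstructions is to perturb the maps at every step. Peres, Simon and Solomyak \cite{PSS} proved absolute continuity for linear systems with independent random errors. For equal ratios they also gave conditions for an $L^2$ density and for a continuous one. B\'ar\'any and Persson \cite{BP} obtained an $L^2$ density, after averaging over the errors, for non-linear systems; see also \cite{Pe}. They generate the errors by an expanding map and apply the transversality method of Tsujii \cite{Ts}.

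We work with the model behind that method. Here the errors are determined by the choices of maps, so they add no entropy. Let $\A=\{0,\ldots,b-1\}$, let $\mu$ be the uniform Bernoulli measure on $\Sigma=\A^{\N}$, and let $\phi$ be a $C^2$ function on $\T=\R/\Z$. For $z\in[0,1]$ and $\omega\in\Sigma$ put $z_0=z$, $z_k=(z_{k-1}+\omega_k)/b$, and
\begin{equation}\label{eF}
F_z(\omega)=\sum_{k=1}^\infty\gamma^{k-1}\bigl(a_{\omega_k}+\phi(z_k)\bigr).
\end{equation}
Let $\nu_z$ be the distribution of $F_z$. Then $\int_0^1\delta_z\times\nu_z\,dz$ is the SRB measure of
\[
T(z,x)=\bigl(bz \bmod 1,\ \gamma x+a_{\lfloor bz\rfloor}+\phi(z)\bigr).
\]
If all $a_i=0$ and $b\gamma>1$, its support is called a fat solenoidal attractor. In that case Tsujii \cite{Ts} proved absolute continuity for generic $\phi$. Avila, Gou\"ezel and Tsujii \cite{AGT} showed, for generic and sufficiently smooth $\phi$, that the density is in the Sobolev space $W^s$ if $b\gamma^{1+2s}>1$. By the Sobolev embedding this gives continuity when $b\gamma^3>1$. Interior points were studied in \cite{BKRU} for $\gamma$ close to $1$. Shen \cite{Sh} obtained an $L^2$ density for $\phi=\sin2\pi z$ whenever $b\gamma>1$, and Ren \cite{Re} found the dimension for all analytic $\phi$.

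Call $\phi$ \emph{$\gamma$-degenerate} if $\phi(z)=g(bz)-\gamma g(z)$ for some real analytic $g$ on $\T$. Then the change of variable $x\mapsto x-g(z)$ removes the perturbation. The function $\cos2\pi z$ is not $\gamma$-degenerate for any $\gamma>0$, since this would force $|\hat g(b^n)|=\gamma^{-n-1}/2$.

\begin{theorem}\label{t1}
Let $b\gamma>1$. There is an open set $\mathcal U\subset C^2(\T)$, containing every real analytic function which is not $\gamma$-degenerate, with the following property. For every $\phi\in\mathcal U$ and all $a_0,\ldots,a_{b-1}$, the SRB measure of $T$ has a H\"older continuous density on $[0,1]\times\R$. Moreover, every $\nu_z$ has a H\"older continuous density, and its support is the closure of its interior.
\end{theorem}

The degenerate functions form a proper subspace of the analytic ones. Hence $\mathcal U\cap C^k$ is open and dense in $C^k(\T)$ for all $k\geq2$. For analytic $\phi$ and $a_i=0$ we get a dichotomy: either the attractor is an analytic curve, or it carries a H\"older continuous invariant density. The theorem also applies to $\varepsilon\cos2\pi z$ for every $\varepsilon\neq0$, even if the unperturbed measure is singular.

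The dichotomy fails in $C^\infty$. Take $b\geq3$, $\gamma<1-1/b$, $a_i=0$, and a non-zero smooth $\phi\geq0$ which vanishes on $[0,1-1/b]$. The attractor is not a curve, but $\nu_z([0,C\gamma^n])\geq(1-1/b)^n$, so no $\nu_z$ has a bounded density.

Our second case is obtained by reversing time. For $1/b<\lambda<1$ let
\[
W(x)=\sum_{n=0}^\infty\lambda^n\phi(b^nx),\qquad D=2+\frac{\log\lambda}{\log b}.
\]
For $\phi=\cos2\pi x$ this is the classical function of Weierstrass. Building on the work of Ledrappier \cite{Le}, it was shown in \cite{BBR} for large $\lambda$, and in \cite{Sh} for all $\lambda$, that its graph has Hausdorff dimension $D$. Ren and Shen \cite{RS} extended this to every analytic $\phi$ for which $W$ is not analytic. The \emph{local time} of a function on an interval is the density, if it exists, of the image of Lebesgue measure under the function.

\begin{theorem}\label{t2}
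Let $\phi$ be real analytic on $\T$ and $1/b<\lambda<1$. Suppose that $W$ is not real analytic. Then for every Lipschitz function $g$, the function $W+g$ has a H\"older continuous local time on $[0,1]$. The exponent does not depend on $g$, and the H\"older norm is bounded in terms of the Lipschitz constant of $g$.
\end{theorem}

\begin{cor}\label{c1}
Under these assumptions, in particular for the classical Weierstrass function, the following holds on $[0,1]$.
\begin{enumerate}
\item The graph of $W$ has positive and finite $D$-dimensional Hausdorff measure, and its Assouad dimension is $D$.
\item Every level set $W^{-1}(y)$ meets at most $Cb^{n(D-1)}$ of the $b$-adic intervals of length $b^{-n}$, with $C$ independent of $y$ and $n$.
\item For all $y$ in an open and dense subset of the range of $W$, we have $0<\mathcal H^{D-1}(W^{-1}(y))<\infty$.
\end{enumerate}
\end{cor}

To our knowledge, continuity in the whole range $b\gamma>1$ was not known even for generic $\phi$, and Theorem \ref{t2} and Corollary \ref{c1} are new also for the cosine. Closely related is the recent work of Algom, Rodriguez Hertz and Wang \cite{ARW} on prescribed projections of non-linear and self-affine measures. It gives densities in $L^1$-based Besov spaces, whereas we need an estimate at every point. Our proof uses that the contraction ratio is constant, so it does not cover the non-linear fibre maps of \cite{BP}. The H\"older exponents are not explicit.

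Both theorems follow from a general one. Let $1/b<\lambda<1$ and let $V\subset\R^d$ be bounded. Suppose that each $a\in\A$ acts on $V$ by a map $v\mapsto va$. For a word $u$ we get $vu$ by applying its letters from left to right, and $[u]\subset\Sigma$ denotes its cylinder. Let $F_v\colon\Sigma\to\R$, $v\in V$, be uniformly bounded continuous functions such that
\begin{equation}\label{erec}
F_v(a\omega)=c(v,a)+\lambda F_{va}(\omega)
\end{equation}
for some numbers $c(v,a)$. Write $\nu_G=\mu\circ G^{-1}$ and $\osc G=\sup G-\inf G$. We assume that there are $C,\Lambda\geq1$, $0<\vartheta<1$ and $\zeta>0$ for which the following holds.
\begin{enumerate}
\item[(A1)] For all $v,v'\in V$, letters $a$ and words $u$,
\begin{gather*}
|vu-v'u|\leq C\vartheta^{|u|},\qquad |v-v'|\leq\Lambda|va-v'a|,\\
\osc(F_v-F_{v'})\leq C|v-v'|.
\end{gather*}
\item[(A2)] For each $M$ there is a radius such that every ball of that radius meets at most two of the sets $Vu$, $u\in\A^M$.
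\item[(A3)] For each large $M$ there is $c_M>0$ such that, if $0<|v-v'|\leq c_M$ and $t\in\R$, then the set $\{|F_v-F_{v'}-t|\leq c_M|v-v'|\}$ meets at most $(b\lambda)^{M/2}$ cylinders of length $M$.
\item[(A4)] $|\widehat{\nu_{F_v}}(\xi)|\leq C|\xi|^{-\zeta}$ for all $v$ and $\xi$.
\end{enumerate}
A function $G$ is \emph{$K$-admissible} if $G=F_v+g$, where $v\in V$ and the oscillation of $g$ on each cylinder $[u]$ is at most $K(\lambda\vartheta)^{|u|}$.

\begin{theorem}\label{t3}
Assume (A1)--(A4). There is $\alpha>0$ such that, for each $K$, the measures $\nu_G$ with $K$-admissible $G$ have densities which are uniformly bounded in $C^\alpha(\R)$.
\end{theorem}

The key Lemma \ref{lkey} is a finite version of the drift arguments of Ratner \cite{Ra} and of Benoist and Quint \cite{BQ}. It gives an analogue of Shmerkin's Frostman bound for self-similar measures \cite{S2}, valid also beyond the natural scale. The idea of combining full dimension with Fourier decay is due to Shmerkin \cite{S1}. The scale invariance of the $L^1$ norms of Littlewood--Paley pieces is used as in \cite{ARW}.

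\section{Proof of Theorem \ref{t3}}

Constants denoted by $C$ may change from line to line. In Lemma \ref{lkey} they depend only on the system. Let $N(n)$ be the largest number of words $w\in\A^n$ for which $F_v([w])$ meets a given interval of length $2\lambda^n$, the maximum being over all $v$ and all intervals. By \eqref{erec}, $N(n+n')\leq N(n)N(n')$. Hence
\[
\kappa=\lim_{n\to\infty}\frac1n\log N(n)
\]
exists, and the pigeonhole principle gives $\kappa\geq\log(b\lambda)>0$.

Given $L>0$, let $\bar m$ denote the normalised restriction of a measure $m$ to $[-L,L]$. Choose a dense sequence $(\varphi_i)$ in the unit ball of $C([-L,L])$. The metric
\[
\varrho(m,m')=\Bigl(\sum_{i\geq1}2^{-i}\Bigl|\int\varphi_i\,d(m-m')\Bigr|^2\Bigr)^{1/2}
\]
defines the weak topology on the probability measures on $[-L,L]$.

\begin{lemma}\label{lfour}
Let $C_0\geq2$, $L\geq10C_0$ and $c_0,\epsilon_0>0$. There is $\eta>0$ with the following property. Let $m_{ij}$, $i,j\in\{0,1\}$, be finite sums of Dirac masses such that
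\begin{enumerate}
\item[(a)] $\bar m_{ij}([-L/2,L/2])\geq\epsilon_0$ for all $i,j$;
\item[(b)] $\varrho(\bar m_{0j},\bar m_{1j})\leq\eta$ for $j=0,1$;
\item[(c)] $m_{i1}$ arises from $m_{i0}$ by moving each Dirac mass by an amount within $\eta$ of $\tau_i$, where $|\tau_i|\leq C_0$ and $|\tau_0-\tau_1|\geq c_0$.
\end{enumerate}
Then $\bar m_{00}([-1,1])\leq8C_0/L$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lfour}]
Take counterexamples with $\eta\to0$. By (a) and (c), the ratios $m_{i0}([-L,L])/m_{i1}([-L,L])$ lie in $[\epsilon_0,1/\epsilon_0]$. Along a subsequence they converge to some $k_i$, the numbers $\tau_i$ converge, and $\bar m_{0j}$ and $\bar m_{1j}$ have a common limit $m_j$. Then $m_0([-1,1])\geq8C_0/L$, and in the limit
\[
m_1(E+\tau_i)=k_i\,m_0(E)\qquad\text{for }E\subset(-L+C_0,L-C_0),\ i=0,1.
\]
So one of the two numbers $h=\pm(\tau_0-\tau_1)$ satisfies $m_0(E+h)\geq m_0(E)$ for all $E\subset[-L/2,L/2]$. Since $0<|h|\leq2C_0$, some positive multiple $h'$ of $h$ has $2<|h'|\leq3C_0$. The intervals $[-1,1]+ih'$ with $0\leq i|h'|\leq L/2-1$ are disjoint, and there are at least $L/(7C_0)$ of them. Each has mass at least $8C_0/L$, which is impossible.
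\end{proof}

\begin{lemma}\label{lkey}
There is $c_1>0$ such that for every sufficiently large $L$ there is $\delta>0$ with the following property. Let $n$ be large, $|\ell-n|\leq\delta n$, $v\in V$, $t\in\R$ and $\omega^*\in\Sigma$. Put
\[
X(w)=\lambda^{-\ell}\bigl(F_v(w\omega^*)-t\bigr),\qquad w\in\A^n,
\]
and let $\W=\{|X|\leq1\}$ and $\W^+=\{|X|\leq L\}$. If $\#\W\geq e^{(\kappa-\delta)n}$, then
\[
\#\W^+\geq c_1L\,\#\W .
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lkey}]
By (A1) there is $C_0\geq2$ such that $\osc(F_{v'}-F_{v''})\leq(C_0-2)|v'-v''|/\sqrt d$ for all $v',v''\in V$. The other constants are chosen in the following order.

Let $\epsilon>0$ be small, depending only on the system, and put $c_1=\epsilon/(8C_0)$. Take $M\geq1/\epsilon$ so large that (A3) holds, $N(M)\leq e^{(\kappa+\epsilon)M}$ and $\kappa M\geq20\log2$. Put $c_0=c_M(\lambda/\Lambda)^M$. Given $L\geq10C_0$, take $\eta$ from Lemma \ref{lfour} with $\epsilon_0=\epsilon/L$. Choose integers $J\geq4L/(\epsilon\eta^2)$ and $B$ with
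\begin{equation}\label{eB}
\vartheta^{B-2-1/\epsilon}<\lambda^{3+1/\epsilon}.
\end{equation}
Finally let $\delta$ be small and $n$ large. We suppose that $\#\W^+<c_1L\,\#\W$ and derive a contradiction.

\emph{Step 1. A block of letters which says little about $X$.} For a word $y$ of length at most $n$, let
\[
m_y=\sum_{x\in\A^{n-|y|}}\delta_{X(xy)}.
\]
If $w$ is uniform in $\W^+$, then $\bar m_y$ is the conditional law of $X(w)$ given that $w$ ends with $y$. Let $j_i=B^i\lceil\sqrt\delta\,n\rceil$ for $0\leq i\leq J$, so that $j_J\leq n$ when $\delta$ is small. The conditional laws given the last $j_i$ letters form a martingale in $i$. Since martingale increments are orthogonal, the expected squared $\varrho$-distances between consecutive terms have sum at most $1$. Hence there is $j=j_i$ such that
\[
\frac1{\#\W^+}\sum_{w\in\W^+}\varrho(\bar m_{w'},\bar m_{w''})^2\leq\frac1J,
\]
where $w'$ consists of the last $j$ letters of $w$ and $w''$ of the last $Bj$ letters.

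We call a word $w$ with $|X(w)|\leq L/2$ \emph{bad} in each of the following cases:
\begin{itemize}
\item $\varrho(\bar m_{w'},\bar m_{w''})>\eta/2$;
\item $\bar m_{w''}([-L/2,L/2])<\epsilon/L$;
\item $w\in\W$ and $\bar m_{w''}([-1,1])\leq8C_0/L$.
\end{itemize}
The number of bad words is at most
\begin{equation}\label{ebad}
\Bigl(\frac4{J\eta^2}+\frac\epsilon L+\frac{8C_0}L\Bigr)\#\W^+\leq3\epsilon\,\#\W.
\end{equation}

\emph{Step 2. Most prefixes branch.} From now on, the probability $\PP$ and the entropy $H$ refer to the uniform measure on $\W$. Put
\[
S=\lceil j/(\epsilon M)\rceil,\qquad p_s=n-j-sM\quad(0\leq s\leq S+1),\qquad r_p=\lambda^{\ell-p}.
\]
For each $p=p_s$ we have $j/2\leq\ell-p\leq(3+1/\epsilon)j$ and $n-p\leq(2+1/\epsilon)j$. By \eqref{eB}, uniformly in $s$,
\begin{equation}\label{esmall}
r_p\to0\quad\text{and}\quad\vartheta^{p-(n-Bj)}/r_p\to0\qquad\text{as }n\to\infty.
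\end{equation}

The total entropy is $\log\#\W\geq(\kappa-\delta)n$. The first $p_S$ letters have entropy at most $\log N(p_S)\leq\kappa p_S+o(n)$. The last $j$ letters, given the earlier ones, have entropy at most $\kappa j+\delta n\log b+o(n)$. Here we used $N$ up to position $\min\{n,\ell\}$ and the trivial bound after it. Since $MS\geq\sqrt\delta\,n$ and $\delta$ is small, we obtain
\begin{equation}\label{eent}
H(w_{p_S+1}\ldots w_{p_0}\mid w_1\ldots w_{p_S})\geq(\kappa-\epsilon)MS.
\end{equation}

For $x\in\A^{p_s}$, $1\leq s\leq S$, let $Y(x)=\{y:xy\in\W\}$. We call $x$ \emph{good} if $Y(x)\neq\emptyset$ and
\begin{enumerate}
\item[(i)] at most $\#Y(x)/10$ bad words begin with $x$;
\item[(ii)] any $e^{\kappa M/2}$ or fewer cylinders of length $M$ contain less than half of $Y(x)$.
\end{enumerate}
By \eqref{ebad}, the prefix of length $p_s$ violates (i) with probability at most $30\epsilon$.

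Given the prefix $x$, the next $M$ letters have entropy at most $\log N(M)\leq(\kappa+\epsilon)M$. If (ii) fails, this entropy is at most
\[
\log2+(\kappa+\epsilon)M-\kappa M/4\leq(\kappa+\epsilon)M-\kappa M/5.
\]
By \eqref{eent}, its mean over $x$ and $s$ is at least $(\kappa-\epsilon)M$. So (ii) fails with probability at most $10\epsilon/\kappa$ on average over $s$. Therefore
\begin{equation}\label{egood}
\sum_{s=1}^S\PP(w_1\ldots w_{p_s}\text{ is not good})\leq C\epsilon S.
\end{equation}

\emph{Step 3. A gap.} Let $p=p_s$, and let $x_0,x_1\in\A^p$ be good with $Y(x_0)\cap Y(x_1)\neq\emptyset$. We claim that
\begin{equation}\label{egap}
|vx_0-vx_1|\leq\sqrt d\,r_p\quad\Longrightarrow\quad|vx_0-vx_1|\leq(\lambda/\Lambda)^Mr_p.
\end{equation}
Suppose that the first inequality holds and the second does not. By \eqref{erec}, as a function of $y$,
\[
Z(y):=X(x_0y)-X(x_1y)=\mathrm{const}+r_p^{-1}(F_{vx_0}-F_{vx_1})(y\omega^*).
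\]
Thus $Z$ has oscillation at most $C_0-2$. Since $|Z|\leq2$ on $Y(x_0)\cap Y(x_1)$, we have $|Z|\leq C_0$ everywhere. In particular $|X(x_1y)|\leq L/2$ for $y\in Y(x_0)$.

We may assume that $\#Y(x_0)\geq\#Y(x_1)$. By (i), for at least four fifths of the $y\in Y(x_0)$ neither $x_0y$ nor $x_1y$ is bad. Let $y_0$ be one of them. By \eqref{esmall} we can apply (A3) to $vx_0$ and $vx_1$. It shows that the $y$ with $|Z(y)-Z(y_0)|\leq c_0$ lie in at most $(b\lambda)^{M/2}\leq e^{\kappa M/2}$ cylinders of length $M$. By (ii), there is therefore $y_1\in Y(x_0)$ such that neither $x_0y_1$ nor $x_1y_1$ is bad and $|Z(y_1)-Z(y_0)|>c_0$.

We apply Lemma \ref{lfour} to $m_{ik}=m_{(x_iy_k)''}$, with $\tau_i=X(x_iy_1)-X(x_iy_0)$. None of the four words is bad. This gives (a), and also (b), because $(x_0y_k)'=(x_1y_k)'$. Moreover $|\tau_0|\leq2$ and $c_0<|\tau_0-\tau_1|\leq C_0-2$.

For (c), let $x\in\A^p$ differ from $x_i$ only in its first $n-Bj$ letters. Then by (A1),
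\[
X(xy_1)-X(xy_0)=r_p^{-1}\bigl(F_{vx}(y_1\omega^*)-F_{vx}(y_0\omega^*)\bigr)=\tau_i+O\bigl(\vartheta^{p-(n-Bj)}/r_p\bigr).
\]
By \eqref{esmall} the error is less than $\eta$, so (c) holds. The lemma now says that $x_0y_0$ is bad. This contradiction proves \eqref{egap}.

\emph{Step 4. The gap leaves no room for entropy.} Let $p=p_s$. Partition $\W$ according to the letters after position $p$ and the cube of the grid $r_p\Z^d$ which contains $vw_1\ldots w_p$. Call this partition $\mathcal P_s$. Let $\mathcal Q_s$ be the partition according to the cube of the grid $(\lambda/\Lambda)^Mr_p\Z^d$ which contains the same point.

An atom of $\mathcal P_s$ meets at most $e^{CM}$ atoms of $\mathcal Q_s$. By \eqref{egap}, its words with a good prefix lie in at most $3^d$ of them. Hence
\[
H(\mathcal Q_s\mid\mathcal P_s)\leq C+CM\,\PP(w_1\ldots w_p\text{ is not good}).
\]
By (A2) and \eqref{esmall}, an atom of $\mathcal Q_s$ leaves at most two possibilities for $w_{p-M+1}\ldots w_p$. For each of them, (A1) determines $vw_1\ldots w_{p-M}$ up to $\sqrt d\,\lambda^Mr_p=\sqrt d\,r_{p-M}$. Thus $H(\mathcal P_{s+1}\mid\mathcal P_s\vee\mathcal Q_s)\leq C$.

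We also have $H(\mathcal P_1)\leq Cj$. Summing over $s$ and using \eqref{egood}, we get
\[
H(\mathcal P_{S+1})\leq Cj+CS+C\epsilon MS\leq C\epsilon MS.
\]
But $H(\mathcal P_{S+1})\geq(\kappa-\epsilon)MS$ by \eqref{eent}. Since $C$ depends only on the system, this is false for small $\epsilon$.
\end{proof}

For a function $G$ on $\Sigma$ let
\[
N_G(n,\ell)=\max_{t\in\R,\ \omega\in\Sigma}\#\{w\in\A^n:|G(w\omega)-t|\leq\lambda^\ell\}.
\]
We fix $0<\sigma<1$ with $\vartheta^{1-\sigma}<\lambda^{2\sigma}$.

\begin{lemma}\label{lflat}
For every $\epsilon>0$ there is $\delta_0>0$ such that for each $K$,
\begin{equation}\label{eflat}
N_G(n,\ell)\leq b^n\lambda^\ell e^{\epsilon(\ell-n)+o(n)},
\end{equation}
uniformly over $K$-admissible $G$ and $n\leq\ell\leq(1+\delta_0)n$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lflat}]
Let $N(n,\ell)=\max_vN_{F_v}(n,\ell)$. This is non-increasing in $\ell$, and $N(n,n)\leq N(n)\leq CN(n,n)$. Apply Lemma \ref{lkey} with $L=\lambda^{-q}$, where the integer $q$ is so large that $c_1\geq e^{-\epsilon q}$. It gives
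\begin{equation}\label{estep}
N(n,\ell)\leq(\lambda e^\epsilon)^qN(n,\ell-q)
\end{equation}
whenever $|\ell-n|\leq\delta n$ and $N(n,\ell)\geq e^{(\kappa-\delta)n}$. The last condition persists when $\ell$ decreases.

Start from $\ell=n$ and iterate \eqref{estep} down to $n-k$, where $k=q\lfloor\delta n/q\rfloor$. We obtain
\[
N(n,n)\leq(\lambda e^\epsilon)^kN(n,n-k)\leq(b\lambda e^\epsilon)^kN(n-k).
\]
Hence $\kappa\leq\log(b\lambda)+\epsilon$. As $\epsilon$ is arbitrary, $\kappa=\log(b\lambda)$.

Now let $n\leq\ell\leq(1+\delta_1)n$, where $\delta_1=\min\{1,\delta,\delta/\log(1/\lambda)\}$. Either $N(n,\ell)<e^{(\kappa-\delta)n}\leq b^n\lambda^\ell$, or we can iterate \eqref{estep} from $\ell$ down to within $q$ of $n$. In both cases \eqref{eflat} holds for the functions $F_v$.

Let $G=F_v+g$ be $K$-admissible. For $x\in\A^p$ there is a number $c_x$ with
\begin{equation}\label{eG}
|G(x\omega)-c_x-\lambda^pF_{vx}(\omega)|\leq K\lambda^p\vartheta^p\qquad\text{for all }\omega.
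\end{equation}
We count the $x\in\A^p$ for which $G([x])$ meets a given interval of length $2\lambda^p$. Fix $M$. By \eqref{eG}, after boundedly many letters each further block of $M$ letters can be chosen in at most $2N(M)$ ways. Since $M$ is arbitrary, the count is at most $(b\lambda)^pe^{o(p)}$.

Take $p=n-\lfloor\sigma n\rfloor$ and $\delta_0=\sigma\delta_1/2$. For large $n$ we have $K\vartheta^p\leq\lambda^{\ell-p}$ and $\ell-p\leq(1+\delta_1)(n-p)$. By \eqref{eG},
\[
N_G(n,\ell)\leq(b\lambda)^pe^{o(p)}\cdot2N(n-p,\ell-p),
\]
and \eqref{eflat} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t3}]
Constants may now depend on $K$, but exponents do not. Let $\chi$ be smooth and even, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Define $\psi$ by $\hat\psi(\xi)=\chi(\xi)-\chi(\xi/\lambda)$, and put $\psi_\ell(t)=\lambda^{-\ell}\psi(\lambda^{-\ell}t)$. Then $\chi+\sum_{\ell\geq1}\hat\psi_\ell=1$, and $\hat\psi_\ell$ vanishes on $|\xi|<\lambda^{1-\ell}$. By the Littlewood--Paley description of H\"older spaces, it suffices to show that $\|\nu_G*\psi_\ell\|_\infty$ decays exponentially.

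Let $\epsilon>0$ be small and take $\delta_0\leq1$ from Lemma \ref{lflat}. For large $\ell$ put
\[
j=\lfloor\delta_0\ell/4\rfloor,\qquad k=\lfloor\sigma j\rfloor,\qquad n=\ell-j-k.
\]
Fix $v_*\in V$ and $\omega^*\in\Sigma$. For $x\in\A^n$, $u\in\A^j$ and $\omega\in\Sigma$, it follows from \eqref{eG}, (A1) and $\vartheta^j\leq\lambda^{2k}$ that
\[
G(xu\omega)=\bigl[G(xu\omega^*)-\lambda^{n+j}F_{v_*u}(\omega^*)\bigr]+\lambda^{n+j}F_{v_*u}(\omega)+O(\lambda^{\ell+k}).
\]
For fixed $u$, the bracket and the next term are independent. Let $\nu_u'$ and $\nu_u''$ be their distributions. By Lemma \ref{lflat},
\begin{equation}\label{eint}
\nu_u'(I)\leq\lambda^\ell e^{3\epsilon j}\qquad\text{for every interval $I$ of length }\lambda^\ell.
\end{equation}
The same bound holds for $\nu_u'*\nu_u''$. Since $\psi$ is a Schwartz function, the mean value theorem gives
\begin{equation}\label{edec}
\nu_G*\psi_\ell=b^{-j}\sum_{u\in\A^j}\nu_u'*\nu_u''*\psi_\ell+R,
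\end{equation}
where $\|R\|_1\leq C\lambda^k$ and $\|R\|_\infty\leq C\lambda^ke^{3\epsilon j}$.

We use \eqref{edec} twice. First, \eqref{eint} gives $\|\nu_u'*\psi_\ell\|_2\leq Ce^{3\epsilon j}$. By (A4), $|\widehat{\nu_u''}|\leq C\lambda^{\zeta k}$ on the support of $\hat\psi_\ell$. Plancherel's theorem yields
\[
\|\nu_u'*\nu_u''*\psi_\ell\|_2\leq Ce^{3\epsilon j}\lambda^{\zeta k}.
\]
The measures are supported in intervals of bounded length. So the $L^1$ norm obeys the same bound, up to an error $O(\lambda^\ell)$ from the tails of $\psi_\ell$. If $\epsilon$ is small enough, we get $c>0$ such that
\begin{equation}\label{eL1}
\|\nu_G*\psi_\ell\|_1\leq Ce^{-c\ell}\qquad\text{for all }\ell\geq1.
\end{equation}

Second, let $\tilde\psi$ be a Schwartz function with $\tilde\psi*\psi=\psi$, and rescale it in the same way. By scaling, $\|\nu_u''*\psi_\ell\|_1=\|\nu_{F_{v_*u}}*\psi_k\|_1$. Hence, for any $\epsilon$, by \eqref{eint} and \eqref{eL1},
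\[
\|\nu_u'*\nu_u''*\psi_\ell\|_\infty\leq\|\nu_u'*\tilde\psi_\ell\|_\infty\,\|\nu_u''*\psi_\ell\|_1\leq Ce^{3\epsilon j}e^{-ck}.
\]
Choose $\epsilon$ again, now with $6\epsilon<\sigma\min\{c,\log(1/\lambda)\}$. Then \eqref{edec} shows that $\|\nu_G*\psi_\ell\|_\infty$ decays exponentially in $\ell$.
\end{proof}

\section{Proof of Theorem \ref{t1}}

Write $e(t)=e^{2\pi it}$ and $za=(z+a)/b$. For $0<\gamma<b$ define
\[
\Psi(z,\omega)=\sum_{k=1}^\infty(\gamma/b)^k\phi'(z_k),
\]
with $z_k$ as in \eqref{eF}. Then
\begin{equation}\label{ePsi}
\Psi(z,a\omega)=(\gamma/b)\bigl(\phi'(za)+\Psi(za,\omega)\bigr).
\end{equation}
The next lemma is essentially the separation dichotomy of Ren and Shen \cite{RS} and of Gao and Shen \cite{GS}. We include a proof. Values $\gamma>1$ are needed in Section \ref{sW}.

\begin{lemma}\label{lsep}
Let $0<\gamma<b$ and $\gamma\neq1$. Let $\phi$ be analytic and not $\gamma$-degenerate. If $\omega\neq\omega'$, then $\Psi(\cdot,\omega)-\Psi(\cdot,\omega')$ is not identically zero on $[0,1]$.
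\end{lemma}

\begin{proof}[Proof of Lemma \ref{lsep}]
We identify $\omega$ with the $b$-adic integer $\sum\omega_kb^{k-1}$. For $\xi\in\Z[1/b]$, the number $e(\xi\omega)$ is then well defined. The function $\Psi(\cdot,\omega)$ is analytic on $\R$ and has the absolutely convergent expansion
\[
\Psi(z,\omega)=\sum_{\xi\in\Z[1/b]}A(\xi)e(\xi\omega)e(\xi z),\qquad
A(\xi)=\sum_{k\geq1,\ b^k\xi\in\Z}(\gamma/b)^k\,\widehat{\phi'}(b^k\xi).
\]
Suppose that $A(\xi)=0$ for all $\xi\notin\Z$. As $A(0)=0$, we then have $\Psi(z,\omega)=\gamma g'(z)$ for an analytic $g$ on $\T$. By \eqref{ePsi}, $\phi(z)-g(bz)+\gamma g(z)$ is constant. Since $\gamma\neq1$, the constant can be absorbed in $g$, so $\phi$ is $\gamma$-degenerate.

Hence $A(\xi)\neq0$ for some $\xi\notin\Z$, and then $A(\xi b^{-j})=(\gamma/b)^jA(\xi)\neq0$ for all $j\geq0$. If $\Psi(\cdot,\omega)=\Psi(\cdot,\omega')$ on $[0,1]$, then this holds on $\R$. Comparing coefficients gives $e(\xi b^{-j}(\omega-\omega'))=1$ for all $j$. So a non-zero integer multiple of $\omega-\omega'$ vanishes. The group of $b$-adic integers is torsion free, and therefore $\omega=\omega'$.
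\end{proof}

Now let $1/b<\gamma<1$. Let $\mathcal U$ be the set of $\phi\in C^2(\T)$ for which there are $M_0\geq1$ and $c>0$ with the following property: for every $z\in[0,1]$ and every interval $I$ of length $c$,
\begin{equation}\label{etr}
\#\{u\in\A^{M_0}:\Psi(z,[u])\cap I\neq\emptyset\}\leq(b\gamma)^{M_0/4}.
\end{equation}
This is a form of the transversality condition of \cite{Ts,AGT}. The set $\mathcal U$ is open, since a small change of $\phi'$ changes $\Psi$ uniformly little.

\begin{lemma}\label{ltr}
Every analytic $\phi$ which is not $\gamma$-degenerate belongs to $\mathcal U$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ltr}]
Let $n_M=\max_{z,t}\#\{u\in\A^M:t\in\Psi(z,[u])\}$. By compactness, for each $M$ there is $c>0$ such that an interval of length $c$ meets at most $n_M$ of the sets $\Psi(z,[u])$, for any $z$. So it suffices to show that $\frac1M\log n_M\to0$. Suppose that this fails.

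Write the points of $\A^\Z$ as $(\theta,\omega)$, with past $\theta=(\ldots,\theta_2,\theta_1)$ and future $\omega$. Put $z(\theta)=\sum_k\theta_kb^{-k}$ and $\pi(\theta,\omega)=(\theta,\Psi(z(\theta),\omega))$. The conditional entropy $H_\PP(\omega_1\mid\pi)$ is concave and upper semicontinuous in $\PP$. Indeed, it is the infimum of $-\int\log f(\omega_1,\pi)\,d\PP$ over continuous $f>0$ with $\sum_af(a,\cdot)=1$.

Let $\PP_M$ be uniform on $n_M$ points which have the same value of $\pi$ and distinct words $\omega_1\ldots\omega_M$. By \eqref{ePsi} and the chain rule, the values of $H(\omega_1\mid\pi)$ for the shifts of $\PP_M$ by $0,\ldots,M-1$ add up to $\log n_M$. Averaging these shifts and passing to a limit, we get a shift invariant $\PP$ with $H_\PP(\omega_1\mid\pi)>0$. Invariant sets are $\theta$-measurable up to null sets, so we may take $\PP$ ergodic. Its entropy $h=H_\PP(\omega_1\mid\theta)$ is positive.

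Choose $\epsilon>0$ with $(h+\epsilon)/\log(b/\gamma)<h/\log b$. Call $\omega'$ \emph{typical} if $\PP([\omega_1'\ldots\omega_n'])\geq e^{-(h+\epsilon)n}$ for all large $n$. Let $Z(\omega)$ be the set of $z$ such that $\Psi(z,\omega)=\Psi(z,\omega')$ for some typical $\omega'\neq\omega$. Take two points which are independent given $\pi$. With positive probability their futures differ, and by the Shannon--McMillan--Breiman theorem both futures are typical. Thus $z(\theta)\in Z(\omega)$ with positive probability.

We claim that $\dim_{\mathrm H}Z(\omega)\leq(h+\epsilon)/\log(b/\gamma)$. Let $z\in Z(\omega)$ with corresponding $\omega'$, and put $E=\Psi(\cdot,\omega)-\Psi(\cdot,\omega')$. By Lemma \ref{lsep} and analyticity, there are integers $j\geq0$ and $K\geq1$ such that
\[
E^{(j)}(z)=0,\qquad|E^{(j+1)}(z)|\geq1/K,
\]
and such that the inequality defining typicality holds for all $n\geq K$. It is enough to treat fixed $j$ and $K$.

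There are at most $e^{(h+\epsilon)n}$ possibilities for $\omega_1'\ldots\omega_n'$. Each of them determines $E^{(j)}$ and $E^{(j+1)}$ up to $O((\gamma/b)^n)$, and $E^{(j+2)}$ is uniformly bounded. So for large $n$ each of them confines $z$ to $O(1)$ intervals of length $O((\gamma/b)^n)$, with constants independent of $n$. This proves the claim.

On the other hand, Birkhoff's theorem gives $-\frac1n\log\PP(\theta_1\ldots\theta_n\mid\omega)\to h$ almost surely. An interval of length $b^{-n}$ corresponds to at most three cylinders in $\theta$. Hence, for almost every $\omega$, the conditional law of $z(\theta)$ vanishes on sets of dimension less than $h/\log b$. So $z(\theta)\notin Z(\omega)$ almost surely, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t1}]
Let $\phi\in\mathcal U$. We apply Theorem \ref{t3} with $\lambda=\gamma$, $V=[0,1]$ and the functions \eqref{eF}. Relation \eqref{erec} and conditions (A1), (A2) are clear, with $\vartheta=1/b$ and $\Lambda=b$.

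Let $I$ be an interval of length $(\gamma/b)^M$. By \eqref{ePsi} we can apply \eqref{etr} to all but boundedly many of the successive blocks of $M_0$ letters. This gives
\begin{equation}\label{etr2}
\#\{u\in\A^M:\Psi(z,[u])\cap I\neq\emptyset\}\leq C(b\gamma)^{M/4}.
\end{equation}
Since
\[
F_z(\omega)-F_{z'}(\omega)=\gamma^{-1}(z-z')\Psi(z,\omega)+O(|z-z'|^2),
\]
condition (A3) follows, with $c_M$ a small multiple of $(\gamma/b)^M$.

To check (A4), put $E(z)=F_z(\omega)-F_z(\omega')$. Then $|E''|\leq C$, and
\[
\int_0^1|\hat\nu_z(\xi)|^2\,dz\leq\iint\Bigl|\int_0^1e(\xi E(z))\,dz\Bigr|\,d\mu(\omega)\,d\mu(\omega').
\]
Cut $[0,1]$ into intervals of length about $\eta^2$. By \eqref{etr2} there is $\beta>0$ such that, for each interval, $|E'|\leq\eta$ at its midpoint with probability at most $C\eta^\beta$. Otherwise $|E'|\geq\eta/2$ on the interval, and integration by parts bounds the integral over it by $C/(|\xi|\eta)$. So the right hand side is at most $C\eta^\beta+C|\xi|^{-1}\eta^{-3}$. With $\eta=|\xi|^{-1/4}$ this is a negative power of $|\xi|$.

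For a single $z$, relation \eqref{erec} and the bound $|F_y-F_{y'}|\leq C|y-y'|$ give
\[
|\hat\nu_z(\xi)|\leq b^{-n}\sum_{u\in\A^n}|\hat\nu_{zu}(\gamma^n\xi)|\leq\int_0^1|\hat\nu_y(\gamma^n\xi)|\,dy+Cb^{-n}\gamma^n|\xi|.
\]
Choosing $n$ with $\gamma^n|\xi|$ comparable to $b^{n/2}$, we obtain (A4).

By Theorem \ref{t3}, the measures $\nu_z$ have densities $\rho_z$ which are bounded in $C^\alpha$. Smoothing at scale $\eta$ and using $|F_z-F_{z'}|\leq C|z-z'|$, we get
\[
|\rho_z(x)-\rho_{z'}(x)|\leq C\eta^\alpha+C|z-z'|\eta^{-2}.
\]
With $\eta=|z-z'|^{1/(2+\alpha)}$ this shows that the SRB density $(z,x)\mapsto\rho_z(x)$ is H\"older continuous. Finally, the support of $\nu_z$ is the closure of the open set $\{\rho_z>0\}$.
\end{proof}

\section{Proof of Theorem \ref{t2} and Corollary \ref{c1}}\label{sW}

In this section $\gamma=1/\lambda\in(1,b)$. If $\phi(z)=g(bz)-\gamma g(z)$ with $g$ analytic, then $W=-\gamma g$ is analytic. So $\phi$ is not $\gamma$-degenerate, and Lemma \ref{lsep} applies. As in \cite{Le,RS}, we consider the functions
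\[
\Gamma_\theta(x)=\int_0^x\Psi(z,\theta)\,dz,\qquad\theta\in\Sigma.
\]
By \eqref{ePsi},
\begin{equation}\label{eGam}
\Gamma_{a\theta}(x)=\gamma\bigl(\phi+\Gamma_\theta\bigr)\Bigl(\frac{x+a}b\Bigr)+\mathrm{const}.
\end{equation}

\begin{lemma}\label{ljet}
There are $d\geq1$ and $c,C>0$ with the following property. Put $v(\theta)=(\Gamma_\theta'(0),\ldots,\Gamma_\theta^{(d)}(0))$. Let $\theta\neq\theta'$ have exactly $k$ initial letters in common, and let $E=\Gamma_\theta-\Gamma_{\theta'}$ and $\Delta=|v(\theta)-v(\theta')|$. Then
\begin{equation}\label{ejet1}
c(\gamma b^{-d})^k\leq\Delta\leq C(\gamma/b)^k,
\end{equation}
and for all $x\in[0,1]$,
\begin{equation}\label{ejet2}
c\Delta\leq\max_{1\leq j\leq d}|E^{(j)}(x)|\leq\max_{1\leq j\leq d+1}|E^{(j)}(x)|\leq C\Delta.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ljet}]
The triples $(x,\theta,\theta')$ with $\theta_1\neq\theta_1'$ form a compact set, on which each $E^{(j)}(x)$ is continuous. By Lemma \ref{lsep}, at each triple some derivative of positive order is non-zero. So there is $d$ such that $P(x)=\max_{1\leq j\leq d}|E^{(j)}(x)|$ is bounded away from zero when $k=0$.

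For general $k$, \eqref{eGam} shows that $E(x)=\gamma^kE_0(x_0+b^{-k}x)+\mathrm{const}$, where $E_0$ is a difference with $k=0$. Hence
\[
c(\gamma b^{-d})^k\leq P(x)\leq C(\gamma/b)^k,\qquad\sup|E^{(d+1)}|\leq C(\gamma b^{-d-1})^k\leq CP(x)
\]
for every $x$. By Taylor's formula, $P(x')\leq CP(x)$ for all $x,x'\in[0,1]$. Since $P(0)$ is comparable to $\Delta$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
By \eqref{ejet1}, the map $\theta\mapsto v(\theta)$ is injective. Let $V$ be its image, and define
\[
v(\theta)a=v(a\theta),\qquad F_{v(\theta)}(\omega)=(W+\Gamma_\theta)\Bigl(\sum_k\omega_kb^{-k}\Bigr).
\]
Relation \eqref{erec} follows from \eqref{eGam} and $W(x)=\phi(x)+\lambda W(bx)$. Lemma \ref{ljet} and \eqref{eGam} give (A1) with $\vartheta=1/(b\lambda)$. The lower bound in \eqref{ejet1} gives (A2).

By \eqref{ejet2}, the interval $[0,1]$ splits into boundedly many intervals, on each of which $|E^{(j)}|\geq c\Delta/2$ for some $1\leq j\leq d$. We use two standard consequences. The first is the sublevel set estimate: for $\eta\leq1$, the set $\{|E-t|\leq\eta\Delta\}$ is covered by $C$ intervals of length $C\eta^{1/d}$. With $\eta=b^{-dM}$ this proves (A3). The second is van der Corput's lemma \cite[Chapter VIII]{St}, with integration by parts when $j=1$:
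\begin{equation}\label{evdc}
\Bigl|\int_0^1e(\xi E(x))\,dx\Bigr|\leq C(|\xi|\Delta)^{-1/d}.
\end{equation}

Apply \eqref{erec} $n$ times, and then the Cauchy--Schwarz inequality in $x$. The function $W$ cancels, and we obtain
\[
|\widehat{\nu_{F_{v(\theta)}}}(\xi)|^2\leq b^{-2n}\sum_{u,u'\in\A^n}\Bigl|\int_0^1e\bigl(\lambda^n\xi(\Gamma_{u\theta}-\Gamma_{u'\theta})(x)\bigr)\,dx\Bigr|.
\]
For $k\leq n$, the proportion of pairs with the same first $k$ letters is $b^{-k}$. By \eqref{ejet1} and \eqref{evdc}, the right hand side is at most
\[
b^{-k}+Cb^k(\lambda^n|\xi|)^{-1/d}.
\]
Choose $n$ with $\lambda^n$ comparable to $|\xi|^{-1/2}$, and let $k$ be a small multiple of $n$. This proves (A4).

If $g$ is Lipschitz, then so is $g-\Gamma_\theta$. Since $\lambda\vartheta=1/b$, the function $W+g=F_{v(\theta)}+(g-\Gamma_\theta)$ is $K$-admissible, with $K$ bounded in terms of the Lipschitz constant of $g$. Theorem \ref{t3} completes the proof.
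\end{proof}

\begin{proof}[Proof of Corollary \ref{c1}]
Let $I$ be a $b$-adic interval of length $b^{-n}$. After rescaling $I$ to $[0,1]$, the restriction of $W$ becomes $\lambda^n(W+g_I)$. The Lipschitz constants of the $g_I$ are uniformly bounded, because $b\lambda>1$. So $W$ has oscillation at most $C\lambda^n$ on $I$. By Theorem \ref{t2}, it has a continuous local time $\rho_I$ on $I$, and
\begin{equation}\label{eloc}
\rho_I\leq C(b\lambda)^{-n}=C|I|^{D-1}.
\end{equation}

Let $I'$ be any interval of length $b^{-n}$. By \eqref{eloc}, the lift of Lebesgue measure to the graph gives mass at most $Cb^{-nD}$ to the square $I\times I'$. By the mass distribution principle, the graph has positive $\mathcal H^D$ measure.

Next let $m\geq n$. By \eqref{eloc}, at most $Cb^m(b\lambda)^{-n}\max\{b^{-n},\lambda^m\}$ of the $b$-adic subintervals of $I$ of length $b^{-m}$ have an image which meets $I'$. Over each of them, the part of the graph in $I\times I'$ is covered by $Cb^m\min\{b^{-n},\lambda^m\}$ squares of side $b^{-m}$. The product of the two bounds is $Cb^{(m-n)D}$. So the graph has finite $\mathcal H^D$ measure and Assouad dimension at most $D$. This proves (1).

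A $b$-adic interval of length $b^{-n}$ which meets $W^{-1}(y)$ is mapped into $[y-C\lambda^n,y+C\lambda^n]$. Since $\rho_{[0,1]}$ is bounded, there are at most $C(b\lambda)^n$ such intervals. This proves (2) and the finiteness in (3).

Finally, the set $\{\rho_{[0,1]}>0\}$ is open and dense in the range of $W$. Fix $y$ in this set. The function $I\mapsto\rho_I(y)$ is additive, and it vanishes unless $y\in W(I)$. It therefore defines a non-zero measure on $W^{-1}(y)$. By \eqref{eloc} and the mass distribution principle, $\mathcal H^{D-1}(W^{-1}(y))>0$.
\end{proof}

\end{document}
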